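\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Cl}{\mathcal C}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Robustly trivial centralizers]{Robustly trivial centralizers for partially hyperbolic flows and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strongest form of Smale's centralizer conjecture for smooth partially hyperbolic systems: on a $C^\infty$-open and dense set, the only diffeomorphisms that commute with the system are its own time-$t$ maps or iterates. This holds among all, volume-preserving and contact flows, and among all, volume-preserving and symplectic diffeomorphisms. For diffeomorphisms one uniformly hyperbolic bundle suffices. The center is arbitrary, and the proof uses neither periodic points nor accessibility.
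\end{abstract}

\maketitle

\section{Introduction}

Smale's twelfth problem \cite{Smale} asks whether a typical diffeomorphism commutes only with its own powers. Here ``typical'' can mean dense, residual, or open and dense. In the $C^1$ topology the residual form is true \cite{BCW} and the open and dense form is false \cite{BCVW}. In the $C^\infty$ topology, the known answers come mostly from uniform hyperbolicity.

For partially hyperbolic systems, Burslem \cite{Burslem} and, in continuous time, Fisher and Hasselblatt \cite{FH} used accessibility to obtain discrete centralizers on $C^1$-open and dense sets. That approach needs $C^1$-perturbations, and it only sees symmetries close to the identity. We remove both limitations.

\subsection*{Statement of results}
Manifolds are closed and connected, and spaces of smooth systems carry the $C^\infty$ topology. Contact flows are the Reeb flows of contact forms and are topologized through the forms.

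\begin{theorem}[Flows]\label{T:flows}
Among all, among volume-preserving, and among contact partially hyperbolic $C^\infty$ flows on a manifold, those with trivial centralizer (Definition \ref{D:trivial}) contain an open and dense set.
\end{theorem}

\begin{theorem}[Diffeomorphisms]\label{T:diffeos}
Among all, among volume-preserving, and among symplectic weakly partially hyperbolic $C^\infty$ diffeomorphisms of a manifold (Definition \ref{D:PH}), those with trivial centralizer contain an open and dense set.
\end{theorem}

The proofs give more. Each system in a dense set has a $C^r$-neighborhood, for some finite $r$, in which all $C^r$ systems, conservative or not, have trivial $C^r$-centralizer. The number $r$ depends only on bounds for the rates of contraction and expansion. We make no claim for small $r$, nor for systems without partial hyperbolicity, where Smale's problem in the $C^\infty$ topology remains open.

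Both theorems include Anosov systems, transitive or not, on any manifold. They also show that abelian actions of higher rank are rare.

\begin{corollary}[No higher rank]
In these open and dense sets no diffeomorphism has a proper root or belongs to a faithful smooth $\Z^2$-action, and every smooth flow that commutes with one of the flows is a constant rescaling of it.
\end{corollary}
\begin{proof}
Contraction along the stable bundle shows that $n\mapsto f^n$ and $t\mapsto\varphi^t$ are isomorphisms of $\Z$ and $\R$ onto the centralizer with its $C^1$ topology. The claims are then statements about $\Z$ and $\R$.
\end{proof}

\subsection*{Centralizers}
\begin{definition}\label{D:trivial}
The \emph{centralizer} of a smooth diffeomorphism $f$ or flow $\varphi^t$ is the group of all smooth diffeomorphisms that commute with it. These need not preserve any volume, symplectic or contact form. The centralizer is \emph{trivial} if it equals $\{f^n\mid n\in\Z\}$ or $\{\varphi^t\mid t\in\R\}$, respectively.
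\end{definition}

\begin{remark}[Earlier work]
Open and dense triviality was proved by Kopell on the circle \cite{Kopell}, and by Palis and Yoccoz for a large class of Axiom A diffeomorphisms and for Anosov diffeomorphisms of tori \cite{PY1,PY2}; see \cite{Fisher,RV} for extensions. For hyperbolic flows see \cite{Sad,JH,BFH}. The perturbations in \cite{BFH} are made on wandering orbits, so they do not reach transitive flows.

Beyond uniform hyperbolicity, Burslem \cite{Burslem} also has residual triviality results, which in the smooth topology concern special families. Gan, Shi, Xu and Zhang \cite{GSXZ} obtained virtually trivial centralizers on an open and dense set of partially hyperbolic diffeomorphisms of $\mathbb T^3$ homotopic to an Anosov automorphism, and they raised the question for all $3$-manifolds. Large centralizers of special systems are studied in \cite{DWX,DWWX}.

The other theme of \cite{FH} is density of accessibility. Its $C^r$ version for diffeomorphisms has been announced by Feng and Zhu, as reported in \cite{RH}. We do not use it.
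\end{remark}

\begin{remark}[Symplectic flows]
Symplectic flows appear as a fourth category in \cite{FH}, but Theorem \ref{T:flows} is false for them. If $X$ is a partially hyperbolic symplectic vector field on a closed manifold, then $\iota_X\omega$ is closed and nowhere zero. A small perturbation makes its cohomology class rational, so that it is the differential of a circle-valued first integral $K$. Every field $u(K)X$ then commutes with $X$. As $\iota_X\omega$ annihilates the stable and unstable bundles, such flows are never accessible either. So statements of this kind about symplectic flows have to be read on energy levels.
\end{remark}

Our mechanism is the roughness of the center-unstable bundle along strong stable leaves. A symmetry is smooth and preserves this bundle, so it has to match one rough pattern with another. We show that generically the pattern identifies the orbit (Section \ref{S:leaf}). Openness requires bounds for symmetries that are independent of the symmetry. We obtain them at points where a suitable distortion function is nearly maximal (Section \ref{S:cent}).

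Several ideas are borrowed. Generic roughness of invariant bundles goes back to \cite{Hasselblatt,HW}, and measuring it along leaves modulo polynomials is the idea behind the templates of Tsujii and Zhang \cite{TZ}. Condition (S2) below is a substitute for the nonstationary normal forms of \cite{GK}, which need spectral assumptions. Lemma \ref{L:growth} is a reparameterization argument in the style of Yomdin and Burguet \cite{Yomdin,Burguet}. Counting codes against independent constraints is familiar from the theory of prevalence \cite{HSY}.

\section{Background}

\begin{definition}[Partially hyperbolic]\label{D:PH}
A \emph{strong stable splitting} of a diffeomorphism $f$ is a continuous invariant splitting $TM=E\oplus F$ with $E\neq0$ such that, for some $\ell\ge1$ and all $x$,
\[
\|Df^\ell|_{E(x)}\|<\min\bigl\{1,\ \|(Df^\ell|_{F(x)})^{-1}\|^{-1}\bigr\}.
\]
We call $f$ \emph{weakly partially hyperbolic} if $f$ or $f^{-1}$ has such a splitting, and \emph{partially hyperbolic} if both do. In the latter case $E^u$ denotes the bundle contracted by $f^{-1}$. These terms apply to a flow through its time-$1$ map.
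\end{definition}

We treat diffeomorphisms by suspending them. From now on the manifold $M$, the space $\Cl$ of smooth vector fields and the invariant bundle $H$ are as in one of two cases.

\emph{Flow case.} $\Cl$ is one of the three spaces in Theorem \ref{T:flows}, and $H=E^u$.

\emph{Suspension case.} $M\to\R/\Z$ is a mapping torus and $H$ is the tangent bundle of the fibers. $\Cl$ consists of the fields that project to the unit field on $\R/\Z$ and have a strong stable splitting, or of those among them that preserve a given volume or symplectic form on the fibers.

In either case $\Cl$ is a Baire space. We write $\varphi^t$ for the flow of $X$, and $W(x)$ for the strong stable leaf of $x$, which is tangent to $E$.

Since $X$ is invariant and bounded, $X\in F$. It has no zero, because on the leaf of a zero it would lie in $E\cap F$, and the flow could not contract that leaf. Also $X\notin H$. We have $\dim F\ge2$, since otherwise the flow would contract volume uniformly. Thus $n=\dim M-1\ge2$. A leaf contains at most one periodic point, since two such points would be asymptotic. If $\varphi^t(W(x))=W(x)$ with $t\neq0$, then $W(x)$ contains a point of period $|t|$, so there are only countably many such $t$.

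Fix $X_0\in\Cl$. Choose a smooth adapted metric and embed $M$ isometrically in $\R^N$. We regard linear maps between tangent spaces as $N\times N$ matrices that vanish on normal vectors, and we extend maps off $M$ by the nearest-point projection. Let $|f|_k$ be the $C^{k-1}$-norm of $f$ plus the Lipschitz constant of $D^{k-1}f$.

There are constants $0<\lambda\le1\le\Lambda$, an integer
\begin{equation}\label{E:k}
k\ge20\Lambda/\lambda,
\end{equation}
and a $C^{k+2}$-neighborhood $\U$ of $X_0$ on which the following standard facts hold uniformly \cite{HPS,Pesin}. Here $\U$ consists of $C^{k+2}$ fields, required in the suspension case to project to the unit field.

\begin{enumerate}
\item[(P1)] $\|D\varphi^t|_E\|\le e^{-2\lambda t}$ for $t\ge0$. For all $t$ we have $\|D\varphi^t\|\le e^{\Lambda|t|}$ and $\operatorname{Lip}(D\varphi^t)\le Ce^{2\Lambda|t|}$.

\item[(P2)] Let $\Pi_x$ be the orthogonal projection to $E(x)$. There is a $\rho>0$ such that the ball of radius $10e^\Lambda\rho$ about $x$ in $W(x)$ is a graph over $E(x)$ of slope less than $1/10$. Let $P(x)$ be its part over $\{|v|\le\rho\}$, parameterized by $\theta_x$ with $\Pi_x(\theta_x(v)-x)=v$. The maps $\theta_x$ are bounded in $C^{k+1}$ and continuous in $(x,X)$, and $\theta_{\varphi^1x}^{-1}\circ\varphi^1\circ\theta_x$ has derivative of norm at most $e^{-\lambda}$.

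\item[(P3)] $|\varphi^t\circ\theta_x|_k\le C$ and $|D\varphi^t\circ\theta_x|_k\le Ce^{2\Lambda t}$ for $t\ge0$.

\item[(P4)] There are $\gamma\in(0,1]$ and $\kappa>0$ such that $F$ and $H$ are $\gamma$-H\"older. If two fields in $\U$ agree to first order along the backward orbit segment of length $L$ of a point, then their bundles $F$ are $Ce^{-\kappa L}$-close at that point, and so are their bundles $H$.
\end{enumerate}
For (P3), note that $\varphi^t$ acts on $P(x)$ as a composition of $C^k$-bounded contractions, and that $D\varphi^t$ is a product of about $t$ matrices that are $C^k$-bounded along these discs. The second part of (P4) is the contraction of invariant cones. The bundles depend continuously on $X$.

Let $\Cl_0\subset\U$ be a small open neighborhood of $X_0$ in $\Cl$. A \emph{symmetry} of $X\in\U$ is a $C^{k+1}$ diffeomorphism that commutes with the flow and preserves $H$. A dominated splitting is determined by its dimensions, so a symmetry preserves $E$ and $F$. For the same reason, preservation of $H$ is automatic in the flow case.

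\section{Rigidity along stable leaves}\label{S:leaf}

A sequence of symmetries need not converge. What will survive in the limit is a map of one leaf together with a rescaled derivative.

\subsection*{Definitions}
\begin{definition}[Leaf symmetry]
Let $X\in\U$ and $x\in M$, and put $x_T=\varphi^T(x)$. A \emph{leaf symmetry of size $R$ at $x$} consists of a map $h\colon W(x)\to M$, linear maps $\Psi(y)\colon T_yM\to T_{h(y)}M$ for $y\in W(x)$, and a number $c\in[0,1]$, with these properties.
\begin{enumerate}
\item[(S1)] $Dh(E)\subset E$, $\Psi(F)\subset F$, $\Psi(H)\subset H$, $\Psi|_E=c\,Dh$ and $\Psi X=c\,X\circ h$.
\item[(S2)] For each integer $T\ge0$, the maps on $W(x_T)$ defined by
\[
h_T(\varphi^Ty)=\varphi^{3T}(h(y)),\qquad
\Psi_T(\varphi^Ty)\,D\varphi^T(y)=D\varphi^{3T}(h(y))\,\Psi(y)
\]
satisfy $|h_T\circ\theta_{x_T}|_k\le R$ and $|\Psi_T\circ\theta_{x_T}|_k\le Re^{5\Lambda T}$.
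\end{enumerate}
\end{definition}

By (P3), $(\varphi^t,D\varphi^t,1)$ is a leaf symmetry. Suppose $X_i\to X$ in $\U$ and each $X_i$ has a leaf symmetry of size $R$. By the Arzel\`a--Ascoli Theorem and a diagonal argument in $T$, a subsequence converges in $C^{k-1}$ on each disc to a leaf symmetry of $X$ of size $R$. We refer to this as \emph{compactness}.

\begin{theorem}[Generic rigidity]\label{T:rigid}
There is a residual set $\mathcal R\subset\Cl_0$ such that every leaf symmetry $(h,\Psi,c)$ of a field in $\mathcal R$, with $h$ nonconstant, satisfies the following on $P(x)$. If $c=0$, then $\Psi=0$. If $c>0$, then $h=\varphi^t$ and $\Psi=c\,D\varphi^t$ for some $t$.
\end{theorem}

\begin{lemma}[Unique continuation]\label{L:unique}
If two maps $h,h'\colon W(x)\to M$ satisfy the first bound in {\rm(S2)} and agree on a nonempty open set, then $h=h'$.
\end{lemma}
\begin{proof}
Suppose they agree near $y_0$, and let $y\in W(x)$. For large $T$ the points $\varphi^Ty_0$ and $\varphi^Ty$ lie in $P(x_T)$ and are $Ce^{-\lambda T}$-close. By Taylor's formula, $h_T$ and $h'_T$ differ by at most $Ce^{-\lambda kT}$ at $\varphi^Ty$. Hence $|h(y)-h'(y)|\le Ce^{(3\Lambda-\lambda k)T}\to0$.
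\end{proof}

\subsection*{Reduction to defects}
\begin{definition}[Defect]
A \emph{defect} of a leaf symmetry is an interior point $y$ of $P(x)$ such that $Dh(y)\ne0$, neither $y$ nor $h(y)$ is periodic, and one of the following holds.
\begin{enumerate}
\item[Type 1:] $c=0$, and the image of $\Psi(y)$ is not contained in $\R X$.
\item[Type 2:] (flow case only) $c=0$, $\Psi(H)=0$ on $P(x)$, and $\Psi(y)\neq0$.
\item[Type 3:] $c>0$, and $h(y)$ is not on the orbit of $y$.
\end{enumerate}
In type 1 we put $(z,p)=(h(y),y)$, and in types 2 and 3 we put $(z,p)=(y,h(y))$. We put $B=F$ in types 1 and 3, and $B=H\oplus\R X$ in type 2.
\end{definition}

We will destroy a defect by moving the bundle $B$ near $z$ without affecting what happens at the partner $p$.

\begin{proposition}\label{P:nodefect}
For $X$ in a residual subset $\mathcal R$ of $\Cl_0$, no leaf symmetry has a defect.
\end{proposition}

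\begin{proof}[Proof of Theorem \ref{T:rigid}]
Constant maps satisfy the first bound in (S2), so Lemma \ref{L:unique} shows that $Dh\ne0$ on a dense set. Hence the set $\Omega$ of interior points $y\in P(x)$ with $Dh(y)\neq0$ and with $y$, $h(y)$ nonperiodic is open and dense in $P(x)$.

Let $c=0$. There is no defect of type 1, so $\Psi$ takes values in $\R X$ on $P(x)$. Then $\Psi(H)\subset H\cap\R X=0$ there. In the suspension case $TM=H\oplus\R X$, and $\Psi X=0$ gives $\Psi=0$. In the flow case $\Psi=0$ because there is no defect of type 2.

Let $c>0$. There is no defect of type 3, so each $y\in\Omega$ has $h(y)=\varphi^t(y)$ for some $t$. This $\varphi^t$ sends $W(x)$ to the leaf containing the image of $h$, which leaves countably many possibilities for $t$. By Baire's theorem one $t$ works on an open set, and $h=\varphi^t$ by Lemma \ref{L:unique}. Now $(h,\Psi-cD\varphi^t,0)$ is a leaf symmetry, and the first case applies to it.
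\end{proof}

To prove Proposition \ref{P:nodefect} we divide the defects into countably many compact families. We first fix flow boxes.

There are constants $0<r_*\ll s_*<1/10$ and $C_0$ such that every $\bar X\in\Cl_0$ has, at every $o\in M$, a flow box $U\cong\Sigma\times[-s_*,s_*]$ with the following properties.
\begin{itemize}
\item $U$ contains the ball of radius $3r_*$ about $o$, at heights between $-s_*/2$ and $s_*/2$.
\item The projection $\pi\colon U\to\Sigma$ has $\|D\pi\|\le C_0$. Moreover $|D\pi(v)|\ge|v|/C_0$ for $v$ in the bundle $E$ of any field in $\U$.
\item $\Sigma$ has coordinates $\zeta\in\R^n$ in which the transverse volume or symplectic form, if there is one, is standard. In the suspension case $\Sigma$ lies in a fiber.
\end{itemize}
Fix a finite $r_*$-dense set of centers $o$. For an integer $j\ge1$ choose $t_1\ge3$ and $t_2\ge t_1+2$ with
\begin{equation}\label{E:t12}
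e^{2\lambda t_1}\ge100\,C_0^2j^2e^{\Lambda},\qquad e^{2\lambda t_2}\ge100\,C_0^2j^2e^{\Lambda t_1}.
\end{equation}

A defect $y=\theta_x(b)$ has \emph{quality} $(j,j',o)$ if the following closed conditions hold.
\begin{enumerate}
\item[(Q1)] The size is at most $j$, $|b|\le\rho-1/j$, and there is a unit vector $e\in E(x)$ with $|D(h\circ\theta_x)(b)e|\ge1/j$.
\item[(Q2)] In type 1, $\Psi(y)$ sends some unit vector to distance at least $1/j$ from $\R X$. In type 2, $\|\Psi(y)\|\ge1/j$. In type 3, $c\ge1/j$.
\item[(Q3)] $|\varphi^t(z)-z|\ge1/j'$ for $s_*\le|t|\le2t_2$. In type 3 also $|\varphi^t(z)-p|\ge1/j'$ for $|t|\le2t_2$.
\item[(Q4)] $|\varphi^{-t_1}(z)-o|\le r_*$.
\end{enumerate}
Every defect has some quality. From now on we fix a type and a quality, and we replace the open requirements in the definition of a defect by (Q1)--(Q4). By compactness, the set $\mathcal B$ of fields in $\Cl_0$ that have such a defect is closed. It therefore suffices to prove the following.

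\begin{proposition}\label{P:perturb}
For $\bar X\in\Cl_0$ and $r\ge k+3$ there are elements of $\Cl_0\smallsetminus\mathcal B$ arbitrarily $C^r$-close to $\bar X$.
\end{proposition}

For the rest of this section $\sigma>0$ is a small scale. Constants $C$ may depend on all the data, but not on $\sigma$, on the random parameter, or on the defect.

\subsection*{The perturbations}
Take the flow box of $\bar X$ at $o$, with coordinates $(\zeta,s)$. Let $\mathbb G$ be $\mathrm{GL}_n$, $\mathrm{SL}_n$ or $\mathrm{Sp}_n$, according to the transverse structure that must be preserved. Let $\mathfrak a$ be the Lie algebra of $\mathbb G\ltimes\R^n$, viewed as affine vector fields.

Extend each $a\in\mathfrak a$ from $[-1,1]^n$ to a field $V_a$ of the same kind, supported in $(-2,2)^n$ and linear in $a$. For $\mathrm{SL}_n$ cut off a primitive of the associated closed form, and for $\mathrm{Sp}_n$ cut off a Hamiltonian.

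Choose $5^n$ disjoint closed intervals in $(0,s_*/2)$. Assign one of them, $I_\nu$, to each $\nu\in\sigma\Z^n$ according to the class of $\nu/\sigma$ modulo $5$, and choose a bump function $\beta_\nu$ on it with integral $1$, from a fixed finite list. The \emph{cells} are the sets
\[
\bigl(\nu+[-2\sigma,2\sigma]^n\bigr)\times I_\nu
\]
that lie over the projection of the ball of radius $2r_*$ about $o$. They are disjoint, and there are at most $C\sigma^{-n}$ of them. Put $\delta=\sigma^r$, choose the $a_\nu$ independently and uniformly in the $\delta$-ball of $\mathfrak a$, and set
\begin{equation}\label{E:Xa}
X_a=\bar X+\sum_\nu\beta_\nu(s)\,\sigma V_{a_\nu}\bigl((\zeta-\nu)/\sigma\bigr).
\end{equation}

In the contact case we instead add $\sum_\nu\beta_\nu(s)K_\nu(\zeta)\,ds$ to the contact form, where $K_\nu$ is the compactly supported Hamiltonian of the $\nu$-th field. The new Reeb field is a multiple of \eqref{E:Xa} and equals $\bar X$ outside the cells. Only orbits, and not their speeds, will matter inside a cell.

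In all cases $X_a$ is $C\sigma$-close to $\bar X$ in $C^r$, and so are the contact forms. Hence $X_a\in\Cl_0$ for small $\sigma$. Over the cube of radius $3\sigma/4$ about $\nu$, the transit map across the cell is affine, and equals $\exp(a_\nu)$ in rescaled coordinates.

An orbit changes its $\zeta$-coordinate by at most $C\sigma\delta$ during a passage through $U$. Consequently an orbit segment of length at most $2L$, with $L\ge1$, meets at most $CL$ cells.

\subsection*{Sampling}
Consider a defect of $X_a$, and now let $\varphi^t$ be the flow of $X_a$. For $u$ in a fixed short interval $J=[0,\ell]$ put $y(u)=\theta_x(b+ue)$. Define $z(u)$ and $p(u)$ from $y(u)$ as before, and put $\hat z(u)=\varphi^{-t_1}(z(u))$.

We take $\ell$ so small, independently of $\sigma$, that (Q1)--(Q3) hold along $J$ with $2j$ and $2j'$ in place of $j$ and $j'$, that $\hat z(J)$ lies within $3r_*/2$ of $o$, and that $(\pi\hat z)'$ is nearly constant. The curves $z$ and $p$ are tangent to $E$, with speeds between $1/(2j)$ and $2j$.

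Let $Q(u)$ be the cell whose index is nearest to the $\zeta$-coordinate of $\hat z(u)$. The orbit of $z(u)$ crosses the affine part of $Q(u)$ near time $-t_1$. We call this the \emph{designated crossing}.

\begin{definition}[Good samples]
Given $L$, a tuple $(u_1,\dots,u_m)\in J^m$ is \emph{good} if the cells $Q(u_i)$ are distinct and the orbit segments
\[
\varphi^{[0,L]}(x),\qquad\varphi^{[-L,L]}(z(u_i)),\qquad\varphi^{[0,L]}(p(u_i))\qquad(1\le i\le m)
\]
meet these cells only in the $m$ designated crossings. In type 3 we require this with $\varphi^{[-L,L]}(p(u_i))$ in place of $\varphi^{[0,L]}(p(u_i))$.
\end{definition}

\begin{lemma}\label{L:sample}
For $L\ge1$, the proportion of tuples that are not good is at most $Cm^2L\sigma$.
\end{lemma}

Preimages of a stable curve may fold, so we need to know that they are straight on the whole.

\begin{lemma}\label{L:growth}
Let $q\colon J\to M$ be tangent to $E$, with $|q|_k$ bounded and $|q'|$ bounded below, and let $\epsilon_0,\epsilon_1\in(0,1/10)$. There is a $Z$, depending only on these bounds, on $\epsilon_0,\epsilon_1$ and on $\U$, with the following property. For every $t\ge0$, $J$ has a finite partition into intervals $I$ on which $v=(\varphi^{-t}\circ q)'$ satisfies
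\begin{equation}\label{E:regular}
|I|^i\sup_I|v^{(i)}|\le\epsilon_0\inf_I|v|\quad(1\le i\le k-2),\qquad |I|\sup_I|v|\le\epsilon_1,
\end{equation}
and for which $\sum_I1/\inf_I|v|\le Z$.
\end{lemma}
\begin{proof}
Put $d=k-2$. We will choose a large time $t_0$ and then decrease $\epsilon_1$. The claim is clear for $t\le t_0$, so it suffices to control one step of length $t_0$.

Suppose \eqref{E:regular} holds on $I$. Rescale $I$ to unit length and let $\mu=\inf|v|\le\epsilon_1$. The new velocity $v^+$ is obtained by applying $D\varphi^{-t_0}$ to $v$, so
\[
e^{\lambda t_0}\inf|v|\le|v^+|\le2e^{\Lambda t_0}\mu.
\]
In the Leibniz formula for $(v^+)^{(d)}$, each term in which the matrix is differentiated is $O(\mu^2)$, with a constant depending on $t_0$. Thus $|(v^+)^{(d)}|\le2e^{\Lambda t_0}\mu$ once $\epsilon_1$ is small.

Cut $I$ into at most $Ce^{\Lambda t_0/d}$ equal pieces. On each piece, reparameterized by the unit interval, $v^+$ is then within $\epsilon_0\mu/10$ in $C^d$ of a polynomial $P$ of degree less than $d$. Cut each piece at the points where $|P|$ crosses a power of $2$. This gives at most $Ct_0$ intervals, on each of which $|P|$ varies by a factor of at most $2$. By Markov's inequality for polynomials, cutting each of these into $C$ equal parts gives the first condition in \eqref{E:regular} for $v^+$. These constants $C$ do not depend on $t_0$.

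We have produced at most $Ct_0e^{\Lambda t_0/d}$ intervals. By \eqref{E:k} we can choose $t_0$ so that this is at most $e^{\lambda t_0}/2$.

Return to the original parameter. Cut any interval that violates the second condition in \eqref{E:regular} into equal parts $I'$ with $\epsilon_1/4\le|I'|\sup_{I'}|v^+|\le\epsilon_1$. These parts contribute at most $8|J|/\epsilon_1$ in total to the new sum. The intervals that were not cut in this last step contribute at most half of the old sum. Hence the sums stay bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:sample}]
The set of $u$ for which $Q(u)$ is a given cell has measure at most $C\sigma$. The segments belonging to $x$, or to one $u_i$, meet at most $CL$ cells. So conflicts with the orbit of $x$, or between different indices, have probability at most $Cm^2L\sigma$.

It remains to bound the set of $u$ for which the relevant segment of $q(u)$, with $q=z$ or $q=p$, meets $Q(u)$ outside the designated crossing. There is a fixed compact set $U'$ in the interior of $U$ such that any such passage contains a time $t\in(s_*/2)\Z$ with
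\begin{equation}\label{E:hit}
\varphi^t(q(u))\in U',\qquad|\pi\varphi^t(q(u))-\pi\hat z(u)|\le C\sigma.
\end{equation}
There are at most $CL$ values of $t$ to consider, and we distinguish three ranges.

Let $t\ge-1$. The curve $\varphi^t\circ q$ is short, so it lies in $U$ if it meets $U'$. By \eqref{E:t12}, the speed of $\pi\varphi^tq$ is less than a tenth of that of $\pi\hat z$, whose velocity is nearly constant. So \eqref{E:hit} holds on a set of measure at most $C\sigma$. This range covers the partner in types 1 and 2.

Let $t\le-t_2$. Apply Lemma \ref{L:growth} with small $\epsilon_0,\epsilon_1$. If \eqref{E:hit} holds somewhere in an interval $I$ of the partition, then $\varphi^t(q(I))\subset U$, and $\pi\varphi^tq$ has nearly constant velocity on $I$. Its speed is at least $\inf_I|v|/C_0$, and by \eqref{E:t12} at least ten times that of $\pi\hat z$. So \eqref{E:hit} holds on a subset of $I$ of measure at most $C\sigma/\inf_I|v|$. These measures add up to at most $C\sigma$.

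Let $-t_2<t<-1$. The passage and the designated crossing contain points at the same height that are $C\sigma$-close. Flowing for a bounded time gives $|\varphi^{t'}(z(u))-q(u)|\le C\sigma$ for some $|t'|\le2t_2$. If $q=z$, the two passages are different, so $|t'|\ge s_*$. For small $\sigma$ this contradicts (Q3).
\end{proof}

\subsection*{Codes}
The next point is that a leaf symmetry is described by a number of parameters that is independent of the number of samples.

Let $T$ be a large integer. The \emph{code} of a defect consists of $x$, $\Pi_x$, $b$, $e$, and the Taylor coefficients of degree less than $k$ at $0\in\R^N$ of the three maps
\begin{equation}\label{E:three}
\theta_{x_T}\circ\Pi_{x_T},\qquad h_T\circ\theta_{x_T}\circ\Pi_{x_T},\qquad\Psi_T\circ\theta_{x_T}\circ\Pi_{x_T},
\end{equation}
all rounded to multiples of $e^{-\lambda kT}$. By (S2) there are at most $e^{DT}$ codes for large $T$, where $D$ depends only on $N,k,\lambda,\Lambda$. We now choose
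\begin{equation}\label{E:choices}
m>\frac{2D}\gamma,\quad T=\Bigl\lceil\frac{2(n+r)}\gamma\log\frac1\sigma\Bigr\rceil,\quad L=\Bigl(3+\frac1\kappa\Bigr)T+t_1+1,\quad\eta=e^{-\gamma T}.
\end{equation}
For small $\sigma$, Lemma \ref{L:sample} shows that at least half of all tuples are good for any given defect.

\begin{lemma}\label{L:compare}
Let $X_a$ and $X_{\tilde a}$ have defects with the same code. Suppose $(u_i)$ is good for the first, and that $a$ and $\tilde a$ differ only in the cells $Q(u_i)$. For small $\sigma$, the points $y=y(u_i)$ and $\tilde y=\tilde y(u_i)$ satisfy
\[
|y-\tilde y|+|h(y)-\tilde h(\tilde y)|+\|\Psi(y)-\tilde\Psi(\tilde y)\|\le e^{-T}.
\]
\end{lemma}
\begin{proof}
The forward segments of length $3T$ of $x$, $y$ and $h(y)$ avoid the cells in which the fields differ. So they are orbit segments of both flows, with the same derivatives, and we may let $\varphi^t$ denote the flow of $X_{\tilde a}$.

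Write $\varphi^Ty=\theta_{x_T}(v)$, where $|v|\le\rho e^{-\lambda T}$. By (S2) and equality of the codes, the values at $v$ of the maps \eqref{E:three} for the two defects differ by at most $\epsilon=Ce^{(5\Lambda-\lambda k)T}$.

Let $y'\in\tilde W(\tilde x)$ be the point with $\varphi^Ty'=\tilde\theta_{\tilde x_T}(\tilde\Pi_{\tilde x_T}v)$. We pull back using (P1) and
\[
h(y)=\varphi^{-3T}(h_T(\varphi^Ty)),\qquad
\Psi(y)=D\varphi^{-3T}(h_T(\varphi^Ty))\,\Psi_T(\varphi^Ty)\,D\varphi^T(y).
\]
The largest loss comes from moving the base point of $D\varphi^{-3T}$, and it is $Ce^{6\Lambda T}e^{5\Lambda T}e^{\Lambda T}$. So by \eqref{E:k},
\[
|y-y'|+|h(y)-\tilde h(y')|+\|\Psi(y)-\tilde\Psi(y')\|\le Ce^{12\Lambda T}\epsilon\le Ce^{-3T}.
\]

It remains to compare $y'$ with $\tilde y$. For $0\le l\le T$ the point $\varphi^ly'$ is within $Ce^{-3T}$ of $\varphi^ly$, and $\varphi^lx$ is within $Ce^{-3T}$ of $\varphi^l\tilde x$. Hence $|\varphi^ly'-\varphi^l\tilde x|\le2\rho$.

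At $l=T$ these two points are $3\rho$-close inside their leaf. If that holds at $l+1$, then they are $3e^\Lambda\rho$-close in the leaf at $l$, and hence $3\rho$-close by (P2). So $y'$ lies on the local graph through $\tilde x$. Its coordinate there is $Ce^{-3T}$-close to $\tilde b+u_i\tilde e$, the coordinate of $\tilde y$. As $\tilde h$ and $\tilde\Psi$ are uniformly Lipschitz on $\tilde P(\tilde x)$, the lemma follows.
\end{proof}

\subsection*{The probability estimate}
All sets of parameters below are projections of Borel sets, so they are Lebesgue measurable.

\begin{lemma}\label{L:prob}
Fix a code, a tuple $(u_i)$, distinct cells $Q_1,\dots,Q_m$, and the parameters of all other cells. Let $\mathcal A$ be the set of values of the remaining parameters for which $X_a$ has a defect with this code such that $(u_i)$ is good and $Q(u_i)=Q_i$. Then $\mathcal A$ has probability at most $(C\eta/\delta)^m$.
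\end{lemma}
\begin{proof}
Choose one element of $\mathcal A$, and let $\zeta_i^*$ be the point where its designated crossing leaves $Q_i$. By Lemma \ref{L:compare}, the corresponding exit point of any other element is $Ce^{-T}$-close to $\zeta_i^*$.

We describe the parameter of $Q_i$ by the pair $(\omega_i,A_i)$. Here $A_i\in\mathbb G$ is the linear part of the affine transit map, and $\omega_i$ is the preimage of $\zeta_i^*$ under that map, in rescaled coordinates. This change of variables has Jacobian bounded above and below, and both new variables range over balls of radius $C\delta$. By Fubini's theorem it suffices to show that, once all $\omega_i$ are fixed, each $A_i$ is confined to a set of Haar measure at most $C\eta\,\delta^{\dim\mathbb G-1}$.

So fix $a\in\mathcal A$, and let $\tilde a\in\mathcal A$ have the same $\omega_1,\dots,\omega_m$. Fix $i$ and drop it from the notation. The points $y,z,p$ are the samples for $a$, and tildes refer to $\tilde a$.

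\emph{The bundle at $z$.} Going backward from $z$, the orbits of the two flows coincide until they reach $Q$. Since $\omega=\tilde\omega$, their entry points into $Q$ are $Ce^{-T}$-close. Before its entry point, the orbit for $a$ avoids all $Q_l$ for a time at least $T/\kappa$. By both parts of (P4), $B$ and $\tilde B$ at the respective entry points are $C\eta$-close.

These bundles contain the flow direction. Modulo that direction they are carried across $Q$ by $A$ and $\tilde A$, and from there to $z$ by one linear isomorphism $\Gamma\colon\R^n\to T_zM/\R X$. The norms of $\Gamma$ and $\Gamma^{-1}$ are bounded. Therefore, modulo $X$,
\begin{equation}\label{E:shear}
\tilde B(z)\text{ is $C\eta$-close to }S\,B(z),\qquad\text{where }S=\Gamma\tilde AA^{-1}\Gamma^{-1}.
\end{equation}

\emph{The constraint.} We choose $v\in B(z)/\R X$ and a covector $\xi$ annihilating $B(z)$. Both will depend only on $a$ and have norms between $1/C$ and $C$. In each case we use (S1) for $\tilde a$, and move from its sample points to those of $a$ by Lemma \ref{L:compare} and H\"older continuity.

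In type 1, $c=0$, so $\Psi$ takes all its values in $F$. Let $v=\Psi(y)v'$ with $v'$ as in (Q2), and let $\xi$ be any unit covector annihilating $F(z)$. Since $\tilde\Psi$ takes its values in $\tilde F$, the vector $v$ is $C\eta$-close to $\tilde B(z)$.

In type 2, let $\xi=\xi'\circ\Psi(y)$, where $\xi'$ is a unit covector that realizes the norm of $\Psi(y)$. Let $v$ be any unit vector. Both $\Psi(B)$ and $\tilde\Psi(\tilde B)$ vanish, so $\xi$ annihilates $B(z)$ and has norm at most $C\eta$ on $\tilde B(z)$.

In type 3, $\|\Psi(y)|_E\|\ge1/C$ by (Q1) and (Q2), and $\Psi(E)\subset E$. So there is a unit covector $\xi'$ annihilating $F(p)$ for which $\xi=\xi'\circ\Psi(y)$ has norm at least $1/C$. Let $v$ be any unit vector; one exists because $\dim F\ge2$. The backward segment of $p$ avoids all $Q_l$, so $\tilde F(p)$ is $Ce^{-T}$-close to $F(p)$ by (P4). As $\tilde\Psi(\tilde F)\subset\tilde F$, the covector $\xi$ again has norm at most $C\eta$ on $\tilde B(z)$.

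Together with \eqref{E:shear} this gives
\begin{equation}\label{E:slab}
|\xi(S^{\pm1}v)|\le C\eta,
\end{equation}
with the minus sign in type 1 and the plus sign otherwise.

The group $\mathbb G$ is transitive on $\R^n\smallsetminus\{0\}$. Hence $\xi(S^{\pm1}v)$, as a function of $\tilde A$, has differential of norm at least $1/C$ at $\tilde A=A$. Its second derivatives are bounded. So within the ball of radius $C\delta$, condition \eqref{E:slab} defines a set of measure at most $C\eta\,\delta^{\dim\mathbb G-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:perturb}]
If $X_a\in\mathcal B$, then at least half of all tuples are good for some defect of $X_a$. By Fubini's theorem, the probability that $X_a\in\mathcal B$ is at most twice the supremum, over tuples, of the probability that the tuple is good for some defect.

For a fixed tuple, sum the bound in Lemma \ref{L:prob} over all codes and all choices of cells. By \eqref{E:choices} we have $\sigma^{-n}\delta^{-1}\le e^{\gamma T/2}$, so
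\[
\mathbb P(X_a\in\mathcal B)\le2e^{DT}(C\sigma^{-n})^m(C\eta/\delta)^m\le Ce^{(D-\gamma m/2)T}.
\]
This tends to $0$ with $\sigma$. Hence some $X_a$ lies outside $\mathcal B$.
\end{proof}

This completes the proofs of Proposition \ref{P:nodefect} and Theorem \ref{T:rigid}.

\section{Centralizers}\label{S:cent}

In this section constants $C$ depend only on $\U$. The main theorems follow from the next one.

\begin{theorem}\label{T:main}
Each $X\in\mathcal R$ has a neighborhood in $\U$ in which every symmetry of every field is a time-$t$ map of its flow.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{T:flows} and \ref{T:diffeos}]
The field $X_0$ was arbitrary and $\mathcal R$ is dense in $\Cl_0$. This gives Theorem \ref{T:flows}.

Let $f_0$ be weakly partially hyperbolic. After inverting it if necessary, its suspension $X_0$ has a strong stable splitting. The return maps $f$ of fields $X\in\mathcal R$ belong to the category of $f_0$ and accumulate on $f_0$.

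Any $f'$ that is $C^{k+3}$-close to such an $f$ is the return map of a field $X'\in\U$ close to $X$; to see this, insert a small isotopy. A $C^{k+3}$ diffeomorphism $g$ that commutes with $f'$ extends along the orbits of $X'$ to a symmetry that preserves each fiber. By Theorem \ref{T:main} this is a time-$t$ map. Then $t$ is an integer, and $g=(f')^t$.
\end{proof}

To prove Theorem \ref{T:main} it is enough to show that all symmetries are close to the flow.

\begin{proposition}\label{P:criterion}
There is an $\epsilon_*>0$ with the following property. Let $X\in\U$, and suppose that for every symmetry $g$ some $\varphi^t\circ g$ is $\epsilon_*$-close to the identity in $C^1$. Then every symmetry is a time-$t$ map.
\end{proposition}
\begin{proof}
Given $g$, choose $t_i$ so that $\varphi^{t_i}\circ g^i$ is $\epsilon_*$-close to the identity. The map $\varphi^{t_{i+l}-t_i-t_l}$ changes the lengths of vectors by factors $1+O(\epsilon_*)$. By (P1), $|t_{i+l}-t_i-t_l|\le C\epsilon_*$. Hence $t=\lim t_i/i$ exists and $|t_i-it|\le C\epsilon_*$. So all powers of $G=\varphi^t\circ g$ are $C\epsilon_*$-close to the identity in $C^1$.

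For small $\epsilon_*$ the maps $G^i-\id\colon M\to\R^N$ are then $\frac12$-Lipschitz. Applying this to $x$ and $G(x)$ gives
\[
|(G^{i+1}x-G^ix)-(Gx-x)|\le\tfrac12|Gx-x|.
\]
Summing over $i<l$ gives $|G^lx-x|\ge\frac l2|Gx-x|$ for all $l$. As $M$ is bounded, $G=\id$.
\end{proof}

Let $g$ be a symmetry of a field in $\U$. By (P1), for each $x$ there is a unique $\tau(x)\in\R$ such that $G_x=\varphi^{\tau(x)}\circ g$ satisfies
\begin{equation}\label{E:norm}
\max_{P(x)}\|DG_x|_E\|=1.
\end{equation}
Put
\[
w(x)=\log\max_{P(x)}\|DG_x\|\ge0,\qquad\Phi=2\Lambda\tau+w.
\]
These functions are continuous. We call $x$ \emph{extremal} if $\Phi(x)\ge\max\Phi-\Lambda$. Lemma \ref{L:bounds} below shows that $g$ gives a leaf symmetry of uniformly bounded size at each extremal point.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\epsilon>0$. We first claim that for all fields near $X$, all their symmetries $g$ and all extremal points $x$,
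\begin{equation}\label{E:close}
|G_x(x)-x|+\|DG_x(x)-D\id(x)\|+w(x)\le\epsilon.
\end{equation}

Otherwise there are counterexamples for fields that converge to $X$. By Lemma \ref{L:bounds} and compactness, their leaf symmetries converge along a subsequence to a leaf symmetry $(h,\Psi,c)$ of $X$ at some point $x$. The normalizations pass to the limit:
\[
\max_{P(x)}\|D\varphi^{-1}Dh\|=1,\qquad\max_{P(x)}\|D\varphi^{-1}\Psi\|=1.
\]
So $h$ is nonconstant and $\Psi$ does not vanish on $P(x)$. Theorem \ref{T:rigid} gives $h=\varphi^t$ and $\Psi=cD\varphi^t$ there. The first normalization and (P1) force $t=1$, and the second then forces $c=1$. Thus the left side of \eqref{E:close} tends to $0$ along the subsequence, a contradiction.

Next we show that, for small $\epsilon$, all points are extremal. Fix a field $Y$ near $X$, with flow $\varphi^t$, and a symmetry $g$. For extremal $x$, the equation
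\[
\langle\varphi^t(g(x))-x,\,Y(x)\rangle=0
\]
has a solution $t(x)$ with $|t(x)-\tau(x)|\le C\epsilon$, by \eqref{E:close}. It is the only one within a fixed distance of $\tau(x)$. By the Implicit Function Theorem, $t$ is locally the restriction of a $C^1$ function, and \eqref{E:close} gives $\|dt\|\le C\epsilon$.

Follow a minimizing geodesic from a maximum point $x_0$ of $\Phi$. As long as it consists of extremal points, $\tau$ stays within $C\epsilon$ of $\tau(x_0)$ and $0\le w\le\epsilon$. So $\Phi\ge\max\Phi-C\epsilon$ along it. If $C\epsilon<\Lambda$, the geodesic can therefore never leave the set of extremal points.

Thus all points are extremal and $|\tau-\tau(x_0)|\le C\epsilon$ on $M$. By \eqref{E:close}, $\varphi^{\tau(x_0)}\circ g$ is $C\epsilon$-close to the identity in $C^1$. Proposition \ref{P:criterion} finishes the proof.
\end{proof}

It remains to prove the bounds at extremal points.

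\begin{lemma}\label{L:bounds}
There is an $R$, depending only on $\U$, such that for every symmetry $g$ and every extremal point $x$ the triple
\[
h=\varphi^1\circ G_x,\qquad\Psi=e^{-w(x)}D(\varphi^1\circ G_x),\qquad c=e^{-w(x)},
\]
restricted to $W(x)$, is a leaf symmetry of size $R$.
\end{lemma}
\begin{proof}
Property (S1) is clear. We prove (S2), starting with first derivatives.

Put $s=\tau(x_T)-\tau(x)+T$, so that
\[
G_{x_T}\circ\varphi^T=\varphi^s\circ G_x,\qquad\varphi^T(P(x))\subset P(x_T).
\]
On $P(x)$ the left side does not expand $E$, while $DG_x$ preserves the length of some vector in $E$. Hence $s\ge0$. The same identity gives $w(x_T)-w(x)\ge-\Lambda(s+T)$. Since $x$ is extremal,
\[
\Lambda\ge\Phi(x_T)-\Phi(x)=2\Lambda(s-T)+w(x_T)-w(x)\ge\Lambda(s-3T).
\]
Therefore $0\le s\le3T+1$ and $w(x_T)-w(x)\le\Lambda+2\Lambda T$. Now $h_T$ is the restriction of $\varphi^{3T+1-s}\circ G_{x_T}$. By \eqref{E:norm} and (P1), on $P(x_T)$ we get
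\begin{equation}\label{E:first}
\|Dh_T\|\le1,\qquad\|\Psi_T\|\le e^{2\Lambda}e^{5\Lambda T},
\end{equation}
where $Dh_T$ is the derivative along the leaf.

For higher derivatives write $[f]=\sup\|D^kf\|$ for a $C^k$ map $f$ on the ball of radius $\rho$. The Landau--Kolmogorov inequalities give $\|f\|_{C^{k-1}}\le\epsilon[f]+C_\epsilon\|f\|_{C^0}$. If $f$ is $2$-Lipschitz, they also give $\|D^if\|\le C(1+[f])^{(i-1)/(k-1)}$ for $1\le i\le k$. With the chain rule this yields two estimates.
\begin{enumerate}
\item[(a)] If $\psi$ is one of the contractions in (P2), then
\[
[f\circ\psi]\le2e^{-\lambda k}[f]+C\|f\|_{C^0}.
\]
\item[(b)] If $f$ is $2$-Lipschitz with values in $M$, then
\[
[\varphi^{-3}\circ f]\le2e^{3\Lambda}[f]+C.
\]
\end{enumerate}
In (b), each term of the chain rule that contains a second or higher derivative of $\varphi^{-3}$ is at most $C(1+[f])^{(k-2)/(k-1)}$.

Put $\alpha_T=[h_T\circ\theta_{x_T}]$. Since $h_T=\varphi^{-3}\circ h_{T+1}\circ\varphi^1$, estimates (a) and (b), \eqref{E:first} and \eqref{E:k} give
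\[
\alpha_T\le4e^{3\Lambda-\lambda k}\alpha_{T+1}+C\le\tfrac12\alpha_{T+1}+C.
\]
For our fixed $g$ the sequence $\alpha_T$ is bounded by (P3), because $h_T$ is the restriction of $\varphi^{2T+1+\tau(x)}\circ g$. Iterating the inequality therefore gives $\alpha_T\le2C$, independently of $g$.

Similarly, put $\alpha'_T=e^{-5\Lambda T}[\Psi_T\circ\theta_{x_T}]$. We have
\[
\Psi_T(y)=D\varphi^{-3}\bigl(h_{T+1}(\varphi^1y)\bigr)\,\Psi_{T+1}(\varphi^1y)\,D\varphi^1(y).
\]
The outer factors have norms at most $e^{3\Lambda}$ and $e^\Lambda$. They are uniformly $C^k$-bounded on $P(x_T)$ by the previous paragraph. The Leibniz rule, interpolation, (a) and \eqref{E:first} give
\[
\alpha'_T\le4e^{9\Lambda-\lambda k}\alpha'_{T+1}+C\le\tfrac12\alpha'_{T+1}+C.
\]
For fixed $g$, (P3) gives $[\Psi_T\circ\theta_{x_T}]=O(e^{4\Lambda T})$, so this sequence is bounded as well. Hence $\alpha'_T\le2C$. The intermediate derivatives are bounded by interpolation, and (S2) follows.
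\end{proof}

\end{document}
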